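# Relaxation to equilibrium in the box-ball system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rigged configuration bijection linearizes the box-ball system. We use this linearization to find the long time behaviour of the system at positive density. Take any translation invariant initial state that is ergodic under the even translations and whose null sets are preserved by the flip of one box. We prove that it converges as time tends to infinity, for every capacity of the carrier. For infinite capacity the density is assumed to be below one half, so that the dynamics is defined. The limit is explicit: the riggings of different lengths become independent, and each family keeps its initial law. In general this limit is not a generalized Gibbs ensemble of the crystal energies. We also show that, in an ergodic invariant measure, the riggings of one length can be coupled to those of greater lengths only through a distal factor.

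## 1 Introduction

The bijection between paths and rigged configurations [KKR, KSS] is the inverse scattering transform of the box-ball system [TS, KOSTY]. The shape of a rigged configuration is conserved, and its riggings move linearly. Sakamoto [Sak] showed that both can be read from the energy functions of crystals. The shape comes from the total energies $E_l$ of [FOY], and the riggings come from partial sums of local energies. For finitely many balls this settles the long time behaviour, since the solitons eventually separate.

At positive density the collisions never end, and one has to study measures. Several families of invariant measures are known [CKST, FG, FNRW]. In particular, Ferrari, Nguyen, Rolla and Wang [FNRW] proved that independent stationary soliton components give an invariant measure. The hydrodynamics of soliton densities is developed in [KMP, CS], and soliton fluctuations in equilibrium in [OSS].

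These works leave open a basic question: does a homogeneous state that is not invariant approach equilibrium, and if so, which one? The usual prediction for an integrable system is a generalized Gibbs ensemble [RDYO]. Here that would be a measure with formal weight $\exp(-\sum_k\beta_kE_k)$. Relaxation is known for free particles and hard rods [DS]. We know of no earlier theorem of this kind for the box-ball system.

We answer the question for the Takahashi–Satsuma system and all its finite-carrier versions. A state $\mu$ determines stationary processes $\nu_1,\nu_2,\dots$, where $\nu_k$ records the riggings of the rows of length $k$. Our main result (Theorem 3.1) is the convergence
$$T_l^{\,t}\mu\longrightarrow\mu^{\rm eq}\qquad(t\to\infty).$$
Here $T_l$ is the time evolution with a carrier of capacity $l$, and $\mu^{\rm eq}$ is rebuilt from independent copies of the $\nu_k$ with $k<l$. No mixing assumption or average over time is needed. The energies see only the means of the $\nu_k$, whereas the limit remembers their whole laws. Our second result (Theorem 3.2) is a converse to the theorem of [FNRW].

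The linearization we use is a form of the known 10-elimination [YYT, MIT]. Its equivalence with rigged configurations is shown in [KS], and the relation with the components of [FNRW] in [MSSS]. We reprove the part that we need. The main new step is that the configuration near the origin at a late time is determined by the remote left tail of the initial configuration. Two further arguments adapt classical ideas. Lemma 5.3 is a zero-one law in the spirit of [AP], and Section 6 carries Furstenberg's analysis of multiple averages [Fu] over to a nonlinear setting.

All results concern type $A_1^{(1)}$ with boxes of capacity one. We do not settle the higher rank case.

Section 2 sets up the dynamics and its linearization. Section 3 states the results, and Section 4 constructs $\mu^{\rm eq}$. Sections 5 and 6 prove the two theorems. The Appendix lists the facts from ergodic theory that we use.

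## 2 Preliminaries

### 2.1 Time evolution

A configuration is an element $\eta\in\{0,1\}^{\mathbb Z}$, where $1$ stands for a ball. The shift is $(S\eta)(x)=\eta(x+1)$. Let $l\in\{0,1,\dots,\infty\}$, with the convention $\infty-1=\infty$. A *carrier* of capacity $l$ for $\eta$ is a sequence of integers $0\le W(x)\le l$ with
$$W(x)=\begin{cases}\min(W(x-1)+1,\,l)&\text{if }\eta(x)=1,\\ \max(W(x-1)-1,\,0)&\text{if }\eta(x)=0.\end{cases}$$
Call $x$ *idle* if $W(x)=W(x-1)$, and let $\tau(x)$ be the indicator of this event. Let $\Omega_l$ be the set of configurations that have a carrier whose idle sites are unbounded in both directions.

Such a carrier is unique. Indeed, two carriers never cross, and the distance between them never increases. Suppose $W(x)>W'(x)$. Then $W>W'$ to the left of $x$. At each idle site of $W$ in that region, $W$ is full and $W-W'$ drops by one. So there are only finitely many such sites. The same comparison shows that $W(x)$ is the limit of the loads of carriers started empty at $y\to-\infty$. In particular, $W(x)$ depends only on $\eta|_{(-\infty,x]}$.

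For $\eta\in\Omega_l$ define
$$(T_l\eta)(x)=\begin{cases}\eta(x)&\text{if $x$ is idle},\\ 1-\eta(x)&\text{otherwise.}\end{cases}$$
For finite $l\geq 1$ this is the evolution given by the combinatorial $R$ on $B^{1,l}\otimes B^{1,1}$. We have $T_0=\mathrm{id}$ and $T_1=S^{-1}$. Read from right to left, $W$ is a carrier for $T_l\eta$ with the same idle sites. Hence $T_l$ is injective.

A *state* is an $S$-invariant probability measure. It is *$l$-admissible* if it is ergodic and gives full measure to $\Omega_l$. For finite $l$, an ergodic state is admissible as soon as a run of $l+1$ zeros has positive probability.

For $l=\infty$ we have
$$W(x)-W(x-1)=2\eta(x)-1+\tau(x)=\eta(x)-(T_\infty\eta)(x).$$
The bounded increments of a stationary process have mean zero. So $T_\infty$ preserves the density $\rho$ of balls, and the idle sites have density $1-2\rho$. An ergodic state is therefore $\infty$-admissible exactly when $\rho<1/2$. In that case $W(x)=\max_{y\le x}\sum_{y<z\le x}(2\eta(z)-1)$.

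### 2.2 Elimination and riggings

Call $x$ a *doublet* of $\eta$ if $\eta(x-1)=\eta(x)$, and a *wall* otherwise. Let $d^\eta(x)$ be the indicator that $x$ is a wall. Suppose the doublets are unbounded in both directions, and list them as $\cdots<x_i<x_{i+1}<\cdots$. Define $\xi(i)\in\{0,1\}$ and $\zeta(i)\in\mathbb Z_{\ge0}$ by
$$\xi(i)=\eta(x_i),\qquad x_{i+1}-x_i=1+2\zeta(i)+d^\xi(i+1).\tag{2.1}$$
This is possible because the number of walls between two consecutive doublets is odd exactly when their values differ. Conversely, every pair $(\xi,\zeta)$ comes from a unique $\eta$ once $x_0$ is given.

**Lemma 2.1.** *Let $1\le l\le\infty$.*

1. *If $\eta\in\Omega_l$, every idle site is a doublet, and*
$$d^{T_l\eta}(x)-d^\eta(x)=\tau(x)-\tau(x-1).\tag{2.2}$$
*Thus $T_l$ moves each idle doublet one step to the right and leaves the other doublets in place.*
2. *If the doublets are unbounded in both directions, then $\eta\in\Omega_l$ if and only if $\xi\in\Omega_{l-1}$. The carrier of $\xi$ is $W(x_i)-\eta(x_i)$, and $i$ is idle for $\xi$ exactly when $x_i$ is idle for $\eta$.*
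3. *If doublets keep their labels when they move, $T_l$ acts by $(\xi,\zeta)\mapsto(T_{l-1}\xi,\zeta)$.*

**Proof.** The load is at least $1$ after a ball, and at most $l-1$ after an empty box. So a wall is never idle.

If $\tau(x-1)=\tau(x)$, both sides of (2.2) vanish. If $x-1$ is idle and $x$ is not, then $x$ is a wall of $\eta$, and flipping $x$ alone makes it a doublet. If $x$ is idle and $x-1$ is not, then $x$ is a doublet, and flipping $x-1$ alone makes it a wall. This proves (1).

The quantity $W-\eta$ takes values between $0$ and $l-1$. It does not change at a wall. At a doublet it obeys the carrier rule for capacity $l-1$. Conversely, a carrier $V$ for $\xi$ gives the carrier $W(x)=V(i)+\eta(x)$ for $x_i\le x<x_{i+1}$. This proves (2).

By (1), an idle doublet keeps its value and every other doublet changes its value. So the new $\xi$ is $T_{l-1}\xi$. The distance $x_{i+1}-x_i$ changes by $\tau^\xi(i+1)-\tau^\xi(i)$. By (2.2) for $\xi$, which is trivial when $l=1$, this is also the change of $d^\xi(i+1)$. Hence $\zeta$ is unchanged. ∎

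Iterating gives pairs $(\xi_k,\zeta_k)$, where $\xi_0=\eta$. Up to a shift of $i$, the number $\zeta_k(i)$ counts the rows of length $k$ with rigging $i$ [KS]. The proofs below do not use this identification.

### 2.3 Components of a state

Let $\mu$ be $l$-admissible with $l\ge1$, and let $e>0$ be its density of doublets. Condition on $0$ being a doublet, put $x_0=0$, and let $\mu^\flat$ be the law of $(\xi,\zeta)$. This is an induced system, so it is ergodic under the joint shift $\sigma$. By Kac's formula, $\zeta(0)$ has finite mean.

For a finite $\sigma$-invariant measure $\lambda$ on pairs with $\int\zeta(0)\,d\lambda<\infty$, define its tower by
$$\lambda^\sharp(C)=\int\sum_{j=0}^{x_1-1}1_C(S^j\eta)\,d\lambda,\tag{2.3}$$
where $\eta$ is built from $(\xi,\zeta)$ with $x_0=0$. Then $\mu=(e\mu^\flat)^\sharp$.

For a cylinder $C$, the integrand in (2.3) depends on finitely many coordinates and is at most $2+2\zeta(0)$. Therefore *the map $\lambda\mapsto\lambda^\sharp$ is weakly continuous on measures with a fixed $\zeta$-marginal of finite mean.*

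Put $\mu_0=\mu$. For finite $k$ with $1\le k\le l$, let $\mu_k$ and $\nu_k$ be the two marginals of $\mu_{k-1}^\flat$. The state $\mu_k$ is $(l-k)$-admissible. We call $\nu_k$ the *$k$-th component* of $\mu$.

Let $p_k$ be the product of the doublet densities of $\mu_0,\dots,\mu_{k-1}$. It is the density of the sites that survive $k$ eliminations. For finite $l$, Lemma 2.1 shows that $p_l$ is the density of idle sites. In the language of [Sak], $p_k$ is the vacancy number per site.

**Lemma 2.2.** *If $\mu$ is $l$-admissible with $l\ge1$, so is $T_l\mu$, and*
$$(T_l\mu)^\flat=(T_{l-1}\times\mathrm{id})\,\mu^\flat .$$
*Consequently $T_l$ sends $\mu_k$ to $T_{l-k}\mu_k$. It preserves $\nu_k$, $p_k$ and the density of idle sites.*

**Proof.** The state $T_l\mu$ is ergodic, being a factor of $\mu$. For finite $l$, Lemma 2.1 and induction give $T_l\Omega_l\subset\Omega_l$. For $l=\infty$, admissibility follows from the conservation of $\rho$.

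By the ergodic theorem, $(T_l\mu)^\flat$ is almost surely the empirical distribution of the pair attached to $T_l\eta$. That pair is a shift of $(T_{l-1}\xi,\zeta)$, which proves the formula. The doublet density is conserved by (2.2). The remaining claims follow by iteration. ∎

## 3 The long time limit as a product of components

For a finite shift invariant measure $m$ on configurations, put
$$\Lambda_km=(m\otimes\nu_k)^\sharp,\qquad\Gamma_K=\Lambda_1\Lambda_2\cdots\Lambda_K .$$
Thus $\Lambda_k$ undoes one elimination, using an independent copy of the $k$-th component. Define
$$\mu^{\rm eq}=\Gamma_{l-1}(p_{l-1}\mu_{l-1})\quad(l<\infty),\qquad\mu^{\rm eq}=\lim_{K\to\infty}\Gamma_K(p_K\mu_K)\quad(l=\infty).$$
Proposition 4.1 shows that the limit exists.

Call a state *tolerant* if flipping one site transforms it into an equivalent measure. In percolation theory this is called the finite energy property.

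**Theorem 3.1.** *Let $2\le l\le\infty$. Let $\mu$ be a tolerant state that is ergodic under $S^2$. If $l=\infty$, assume $\rho<1/2$. Then*
$$T_l^{\,t}\mu\longrightarrow\mu^{\rm eq}\quad\text{weakly as }t\to\infty .$$
*The same conclusion holds for every $l$-admissible state whose components $\nu_k$, $k<l$, have completely positive entropy.*

The hypothesis covers every Markov chain of finite order with positive transition probabilities, subject to the density condition when $l=\infty$. It also covers states that are not mixing. An example is given by independent boxes whose occupation probabilities in $(0,1)$ are modulated by an irrational rotation. For finite $l$ all densities are allowed, including $1/2$.

For a $T_l$-invariant state $\mu$, let $\mathcal I(\mu)$ be the $\sigma$-algebra of $T_l$-invariant sets.

**Theorem 3.2.** *Let $1\le l\le\infty$, and let $\mu$ be $l$-admissible and $T_l$-invariant.*

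1. *The shift acts distally on $\mathcal I(\mu)$. In particular, if $\mu$ is weakly mixing under $S$, it is ergodic under $T_l$.*
2. *For $1\le k<l$, the sequences $\xi_k$ and $\zeta_k$ are conditionally independent under $\mu_{k-1}^\flat$, given the distal factor $\mathcal I(\mu_k)$.*
3. *If all $\nu_k$ with $k<l$ are weakly mixing, then $\mu=\mu^{\rm eq}$.*

Theorem 3.1 and Proposition 4.1 also identify a complete set of conserved quantities.

**Corollary 3.3.** *A state satisfying the hypotheses of Theorem 3.1 is invariant if and only if $\mu=\mu^{\rm eq}$. Two such states have the same limit if and only if they have the same $\nu_k$ for all $k<l$ and, when $l$ is finite, the same $\mu_{l-1}$.*

**Remark 3.4.** The weight $\exp(-\sum_k\beta_kE_k)$ depends on $\zeta_1$ only through $\sum_i\zeta_1(i)$. So the first component of a generalized Gibbs ensemble is i.i.d. geometric; see [FG]. Since $\mu^{\rm eq}$ has the same first component as $\mu$, it can be such an ensemble only if this was already true of the initial component.

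The simplest conserved quantity responsible for this is the combined density of the words $0010$ and $1101$. It equals $p_1\,\nu_1(\zeta(0)\ge1)$.

**Example 3.5.** Let $\mu$ be symmetric under $0\leftrightarrow1$, and let its walls form a Markov chain. A wall follows a wall with probability $a$, and follows a doublet with probability $b$, where $0<a,b<1$. This is the Ising chain with nearest and next-nearest neighbour couplings. Theorem 3.1 applies for every finite $l\ge 2$.

The component $\nu_1$ is i.i.d., with
$$\nu_1(\zeta(0)\ge j)=b\,a^{2j-1}\qquad(j\ge1).$$
It is geometric only if $a=b$. So for $a\ne b$ the limit is not a generalized Gibbs ensemble.

For $l=2$ the limit is easy to evaluate, because the walls of $\xi_1$ are i.i.d. with probability $b/(1+a)$. The probability that a doublet is followed by a doublet starts at $1-b$ and tends to
$$(1-ab)\Big(1-\frac b{1+a}\Big)=1-b+\frac{ab(b-a)}{1+a}.$$

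**Remark 3.6.** Both theorems need a hypothesis that excludes periodic components. Take $\xi=(0011)^\infty$ and $\zeta=(1000)^\infty$. Then $T_2$ shifts $\xi$ against $\zeta$, and the resulting states cycle with period four. Next take $\xi=(110000)^\infty$ and $\zeta=(10)^\infty$. Here $T_\infty$ shifts $\xi$ by two, so the resulting state is $T_\infty$-invariant although $\xi$ and $\zeta$ are dependent.

## 4 Construction of the equilibrium state

For a finite shift invariant measure $m$, let $|m|$ be its total mass. Let $w(m)$ be the mass of the event that $0$ is a wall, and $\beta(m)$ the mass of the event that $0$ holds a ball. We call these three numbers the *moments* of $m$.

Let $z_k$ be the mean of $\nu_k$. By (2.1), and because half of the walls hold a ball,
$$\begin{aligned}w(\Lambda_km)&=w(m)+2z_k|m|,\\ |\Lambda_km|&=|m|+w(\Lambda_km),\\ \beta(\Lambda_km)&=\beta(m)+\tfrac12w(\Lambda_km).\end{aligned}\tag{4.1}$$
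This computation uses only the two marginals. Hence the same formulas give the moments of $p_{k-1}\mu_{k-1}$ from those of $p_k\mu_k$. In particular, $\Gamma_K(p_K\mu_K)$ is a probability measure.

**Proposition 4.1.** *Let $\mu$ be $l$-admissible, with $l\ge1$.*

1. *Let $l=\infty$. The limit defining $\mu^{\rm eq}$ exists and depends only on the $\nu_k$. If $m_K$ is shift invariant and has the same moments as $p_K\mu_K$, then $\Gamma_Km_K\to\mu^{\rm eq}$.*
2. *If the $\nu_k$ with $k<l$ are weakly mixing, then $\mu^{\rm eq}$ is $l$-admissible and $T_l$-invariant. It has the same $\nu_k$ for $k<l$ and, for finite $l$, the same $\mu_{l-1}$.*

**Proof.** (1) Write $(p_K,w_K,\beta_K)$ for the moments of $p_K\mu_K$. We first record three bounds.

- Idle sites survive all eliminations, so $p_K\ge1-2\rho$.
- By (4.1), the numbers $w_K=p_K-p_{K+1}$ are nonincreasing and summable. So $Kw_K\to0$.
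- Each elimination lowers the load at a surviving ball by one, and that load is always positive. So $\beta_K\le\mu(W(0)>K)\to0$.

By (4.1) we have $|\Gamma_Km|=A_K|m|+B_Kw(m)$, where $A_0=1$, $B_0=0$ and
$$B_K=A_{K-1}+B_{K-1},\qquad A_K=A_{K-1}+2z_KB_K .$$
Thus $B_K\le KA_K$. Taking $m=p_K\mu_K$ gives $A_K\le1/p_K\le1/(1-2\rho)$.

Fix $R\ge2$. For $0\le j<x_1$, the sites $j,\dots,j+R-1$ lie in $[0,x_{R-1}]$. Their values are therefore determined by $\zeta$ and $\xi(0),\dots,\xi(R-1)$. It follows that the marginal of $\Gamma_Km$ on $[0,R)$ is a positive linear function of the marginal of $m$ on $[0,R)$.

Suppose that $w(m)\le w_K$ and $\beta(m)\le\beta_K$. Let $\delta_0$ be the point mass at the empty configuration. On $[0,R)$ we have $m\ge(|m|-R\beta_K)\delta_0$, and the inequality persists after applying $\Gamma_K$. Comparing total masses gives
$$\big\|\Gamma_Km-|m|\,\Gamma_K\delta_0\big\|_R\le\frac{2R\beta_K+Kw_K}{1-2\rho}\longrightarrow0,\tag{4.2}$$
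where $\|\cdot\|_R$ is the total variation norm of the marginal on $[0,R)$.

For $K'\ge K$ we can write $\Gamma_{K'}(p_{K'}\mu_{K'})=\Gamma_Km$, where $m$ has the moments of $p_K\mu_K$. So (4.2) shows that the sequence is Cauchy on every window. It also shows that $\Gamma_Km_K$ and $p_K\Gamma_K\delta_0$ have the same limit $\mu^{\rm eq}$. This limit is the limit of the normalizations of $\Gamma_K\delta_0$, so it depends only on the $\nu_k$.

(2) The product of an ergodic system with a weakly mixing one is ergodic, and so is a tower over it. For finite $l$, the claim now follows from Lemmas 2.1 and 2.2 by induction, starting from $T_1=S^{-1}$.

Let $l=\infty$. Apply (1) to each $\mu_K$. The continuity of $\sharp$ gives
$$\mu^{\rm eq}=\Gamma_K(p_K\mu_K^{\rm eq})\qquad\text{for every }K.$$

Let $m'\le\mu^{\rm eq}$ be shift invariant. Its restriction to the base of the tower has a $\sigma$-invariant density with respect to $p_1\mu_1^{\rm eq}\otimes\nu_1$. Since $\nu_1$ is weakly mixing, this density depends only on $\xi$. Iterating, we get $m'=\Gamma_Km'_K$ with $m'_K\le p_K\mu_K^{\rm eq}$. By (4.2), $m'$ is a multiple of $\mu^{\rm eq}$. So $\mu^{\rm eq}$ is ergodic.

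It has density $\rho$, so it is admissible, and its components are the $\nu_k$. The same applies to each $\mu_K^{\rm eq}$. Lemma 2.2 now gives $T_\infty\mu^{\rm eq}=\Gamma_K(p_KT_\infty\mu_K^{\rm eq})$ for every $K$. The dynamics preserves moments, so (1) shows that this measure equals $\mu^{\rm eq}$. ∎

## 5 Proof of Theorem 3.1

### 5.1 Loss of memory

In this subsection $\mu$ is $l$-admissible with $l\ge1$. Put $\eta_t=T_l^{\,t}\eta$, and let $W_t$ and $\tau_t$ be its carrier and its idle indicator.

**Lemma 5.1.** *Almost surely, every site is idle at infinitely many times.*

**Proof.** Put $J_t(x)=\sum_{s=0}^{t-1}\tau_s(x)$. Summing (2.2) over time gives
$$|J_t(x)-J_t(x-1)|\le1.\tag{5.1}$$
So the event that $J_t(0)$ stays bounded is shift invariant, and it has probability $0$ or $1$. If it had probability $1$, bounded convergence would give $\mathbb E J_t(0)/t\to0$. But by Lemma 2.2, $\mathbb EJ_t(0)/t$ is the density of idle sites, which is a positive constant. ∎

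**Proposition 5.2.** *Let $g$ depend on finitely many sites, and let $M\ge0$. There are functions $g_t$ of $\eta|_{(-\infty,-M]}$, bounded by $\|g\|_\infty$, such that*
$$\mu\big(g(\eta_t)\ne g_t\big)\longrightarrow0 .$$

**Proof.** Define $X_0=-M$ and
$$X_{t+1}=\begin{cases}X_t+1&\text{if }W_t(X_t)\in\{0,l\},\\ X_t&\text{otherwise.}\end{cases}$$
We claim that $X_t$ and $\eta_t|_{(-\infty,X_t]}$ are functions of $\eta|_{(-\infty,-M]}$.

Suppose this holds at time $t$. These data determine $W_t$ and $\eta_{t+1}$ on $(-\infty,X_t]$, and hence $X_{t+1}$. An empty carrier leaves the next box empty, whatever that box contained. A full carrier leaves it occupied. So $\eta_{t+1}(X_t+1)$ is also determined whenever $X_{t+1}=X_t+1$. This proves the claim.

If $X_t$ remained at $x$ from some time on, the site $x+1$ would never be idle again. By Lemma 5.1, $X_t\to\infty$ almost surely. Take $g_t=g(\eta_t)$ when $(-\infty,X_t]$ contains all sites on which $g$ depends, and $g_t=0$ otherwise. ∎

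### 5.2 Components of a tolerant state

**Lemma 5.3.** *Let $\mu$ be tolerant and ergodic under $S^2$. Then $\mu_1$ has the same two properties, and $\nu_1$ has completely positive entropy.*

**Proof.** Tolerance gives every finite word positive probability. In particular, $\mu^\flat$ is defined.

*Ergodicity under $\sigma^2$.* Suppose $\mu^\flat$ is not ergodic under $\sigma^2$. Then there is a function $\chi$ with values $\pm1$ and $\chi\circ\sigma=-\chi$. For a doublet $x$ of $\eta$, consider
$$(-1)^{x+\eta(x)}\,\chi(\text{the pair seen from }x).$$
By (2.1), this does not depend on the choice of $x$. It changes sign under $S$, which contradicts the ergodicity of $S^2$. Hence $\mu^\flat$ and both its marginals are ergodic under $\sigma^2$.

*Tolerance of $\mu_1$.* By stationarity it suffices to treat the flip of $\xi(2)$. This flip changes $x_3-x_1$ by $0$ or $\pm2$. Almost surely there is a first $j\ge3$ with $\zeta(j)\ge1$. Change $\zeta(j)$ by $0$ or $\mp1$ to restore the total length.

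The resulting configuration $\eta'$ differs from $\eta$ at finitely many sites. The map $\eta\mapsto\eta'$ is a finite composition of flips on each of countably many measurable sets. So preimages of null sets are null. Therefore the flip of $\xi(2)$ preserves the null sets of $\mu_1$.

*Entropy of $\nu_1$.* Let $\varphi_x$ flip the site $x$. We first show that, for every bounded measurable $F$,
$$\|F-F\circ\varphi_x\|_{L^1(\mu)}\longrightarrow0\qquad(x\to\infty).\tag{5.2}$$
This is clear when $F$ depends on finitely many sites. The densities $d(\varphi_x\mu)/d\mu$ are translates of a single integrable function, so they are uniformly integrable. Thus (5.2) extends to all bounded $F$ by approximation in $L^1$.

Let $f(\zeta)$ be bounded and measurable with respect to the right tail of $\zeta$. On the event that $0$ is a doublet, put $F=f(\zeta)$ and $F'=f(\sigma^2\zeta)$. Put $F=F'=0$ elsewhere.

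For $x\ge3$, let $D_x$ be the event $\eta(x-1)=\eta(x)=\eta(x+1)=0$. On $D_x$, the flip $\varphi_x$ turns two doublets into walls. The labels of all later doublets drop by two, so the new sequence $\zeta$ agrees with $\sigma^2\zeta$ far to the right. Hence $F\circ\varphi_x=F'$ on $D_x$, and (5.2) gives
$$\int 1_{D_x}\,|F-F'|\,d\mu\longrightarrow0 .$$
Average over $x$ and apply the ergodic theorem. We get $\mu(D_3)\,\|F-F'\|_1=0$, so $f=f\circ\sigma^2$ almost surely. Thus $f$ is constant.

The right tail of $\nu_1$ is therefore trivial. Since $\zeta(0)$ has finite mean, it has finite entropy, and (A1) applies. ∎

### 5.3 Convergence

**Proof of Theorem 3.1.** A state satisfying the first hypothesis is $l$-admissible by Section 2.1. By Lemma 5.3 and induction, all its components have completely positive entropy. So it suffices to prove the second assertion.

Fix $1\le k<l$, and work under $\mu_{k-1}^\flat$. Let $f(\zeta_k)$ and $g(\xi_k)$ be bounded functions of finitely many coordinates, with $\mathbb Ef=0$. Let $\mathcal F_M$ be generated by $\xi_k|_{(-\infty,-M]}$. Proposition 5.2, applied to $\mu_k$ and $T_{l-k}$, gives
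$$\limsup_{t\to\infty}\big|\mathbb E\,f(\zeta_k)\,g(T_{l-k}^{\,t}\xi_k)\big|\le\|g\|_\infty\,\big\|\mathbb E(f\mid\mathcal F_M)\big\|_1 .$$
As $M\to\infty$, the conditional expectation converges to $\mathbb E(f\mid\bigcap_M\mathcal F_M)$. By (A1), this tail $\sigma$-algebra is a factor of entropy zero. By (A2), it is independent of $\zeta_k$. Hence
$$\mathbb E\,f(\zeta_k)\,g(T_{l-k}^{\,t}\xi_k)\longrightarrow0.\tag{5.3}$$

Any sequence of times tending to infinity has a subsequence along which, for every $k<l$, the measure $p_kT_{l-k}^{\,t}\mu_k$ converges to some $m_k$. By Lemma 2.2 and (5.3),
$$p_k\,\big(T_{l-k+1}^{\,t}\mu_{k-1}\big)^\flat\longrightarrow m_k\otimes\nu_k$$
along this subsequence. The continuity of $\sharp$ gives $m_{k-1}=\Lambda_km_k$. Thus $m_0=\Gamma_Km_K$ for every $K<l$.

If $l$ is finite, $\mu_{l-1}$ evolves by the shift $T_1$. So $m_{l-1}=p_{l-1}\mu_{l-1}$, and $m_0=\mu^{\rm eq}$. If $l=\infty$, each $m_K$ has the moments of $p_K\mu_K$, and Proposition 4.1(1) gives $m_0=\mu^{\rm eq}$.

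Every limit point of $T_l^{\,t}\mu$ is therefore $\mu^{\rm eq}$. ∎

## 6 Proof of Theorem 3.2

Let $\mu$ be $l$-admissible and invariant under $T=T_l$. Since $T$ is injective, the field $\eta_t(x)$ is defined almost surely for all $(x,t)\in\mathbb Z^2$, and it is stationary in both variables. Let $\mathcal P$ be its set of idle points. Let $\mathbb P$ be $\mu$ conditioned on $(0,0)\in\mathcal P$.

### 6.1 Riggings as coordinates in space-time

By Lemma 2.1, a point of $\mathcal P$ survives to every level $k\le l$. At each level, give the label $0$ to the site coming from the origin, and transport labels in time as in Lemma 2.1(3). Let $u_k$ be the label of a point $(x,t)\in\mathcal P$ at level $k$, so that $u_0=x$.

Define $N_k$ by $N_k(0)=0$ and $N_k(i+1)-N_k(i)=\zeta_k(i)$. It does not depend on time. The next identity is the infinite-volume form of the second difference relation for vacancy numbers.

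**Lemma 6.1.** *On $\mathcal P$ we have*
$$u_{k-1}+u_{k+1}=2u_k+2N_k(u_k)\qquad(1\le k<l).\tag{6.1}$$
*For each finite $k$ with $1\le k\le l$, the map $(u_{k-1},u_k):\mathcal P\to\mathbb Z^2$ is almost surely a bijection.*

**Proof.** It suffices to prove (6.1) for $k=1$. Let $x_i(t)$ be the position of doublet $i$ at time $t$. Let $h_t(i)$ be the label of the last doublet of $\xi_1$ at or before $i$, at time $t$. Consider
$$x_i(t)+h_t(i)-2i-2N_1(i).$$
By (2.1), this does not depend on $i$. In one time step, $x_i$ increases by one and $h(i)$ decreases by one if $i$ is idle, and otherwise neither changes. So the expression does not depend on $t$ either. It vanishes at $i=t=0$, which gives (6.1).

Now fix $x$. By Lemma 5.1 and Poincaré recurrence, $x$ is idle infinitely often in both directions of time. The label $u_1$ drops by one from each such time to the next. Hence $(u_0,u_1)$ is a bijection. By (6.1), the passage from one consecutive pair of coordinates to the next is a bijection of $\mathbb Z^2$. ∎

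Moving the origin to another point of $\mathcal P$ subtracts the labels of that point from all labels. So each coordinate system in Lemma 6.1 defines an action of $\mathbb Z^2$ by changes of origin. These maps are bijective and are piecewise of the form $S^xT^t$. Hence they preserve $\mathbb P$.

### 6.2 A tower of compact extensions

Put $Z_k=\zeta_k$ for $k<l$, and put $Z_l=(\xi_l,\zeta_l)$ if $l$ is finite. Moving the origin to a point with labels $(u_k)$ shifts $Z_k$ by $u_k$. Let $\mathcal Y_K$ be generated by $Z_1,\dots,Z_K$, with $\mathcal Y_0$ trivial. By (6.1), each $\mathcal Y_K$ is invariant under the action defined by $(u_0,u_1)$.

*The $\mathcal Y_K$ generate the whole $\sigma$-algebra.* Indeed, $\eta|_{[-R,R]}$ is determined by $\zeta_1,\dots,\zeta_K$ and $\xi_K|_{[-R,R]}$. This settles the case of finite $l$. For $l=\infty$, the law of $\xi_K$ under $\mathbb P$ is $\mu_K$ conditioned on an event of probability $(1-2\rho)/p_K$. So $\xi_K$ has a ball in $[-R,R]$ with probability at most $(2R+1)\beta_K/(1-2\rho)$, which tends to zero.

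Let $B$ be the first return map of $T$ to the event that $0$ is idle. It moves the origin to $(u_0,u_1)=(0,-1)$. Restriction to this event identifies $T$-invariant functions with $B$-invariant functions.

This identification preserves the measure. Indeed, $\mathbb E_\mu(\tau(0)\mid\mathcal I(\mu))=\lim_t J_t(0)/t$ is shift invariant by (5.1), and hence constant. For a $T$-invariant function $g$, moving the origin to any point with $u_0=h$ gives $g\circ S^h$.

Let $\mathcal I_K$ consist of the $B$-invariant sets in $\mathcal Y_K$. It is invariant under $S$. Conditional expectation on $\mathcal Y_K$ commutes with $B$, so
$$\mathbb E(g\mid\mathcal Y_K)=\mathbb E(g\mid\mathcal I_K)\qquad\text{for invariant }g.\tag{6.2}$$
By martingale convergence, the $\mathcal I_K$ generate $\mathcal I(\mu)$.

**Lemma 6.2.** *For finite $K$ with $1\le K\le l$, the system $(\mathcal I_K,S)$ is a compact extension of $(\mathcal I_{K-1},S)$.*

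**Proof.** Let $g$ be bounded, real and $\mathcal I_K$-measurable. Put $a_h=\mathbb E(g\cdot g\circ S^h\mid\mathcal I_{K-1})$, and suppose that
$$\frac1H\sum_{h=1}^H\|a_h\|_1\longrightarrow0.\tag{6.3}$$
By (A3), it suffices to show that $g=0$.

Let $C$ move the origin to $(u_{K-1},u_K)=(1,0)$. It fixes $Z_K$, and by (6.1) it preserves $\mathcal Y_{K-1}$. Let $c_m$ be the coordinate $u_0$ of the point with $(u_{K-1},u_K)=(m,0)$. Then $g\circ C^m=g\circ S^{c_m}$. Solving (6.1) downwards gives three properties.

- Each $c_m$ is $\mathcal Y_{K-1}$-measurable.
- We have $0=c_0<c_1<c_2<\cdots$. To see this, let $\delta_k$ be the change of $u_k$ from $m$ to $m+1$. Then $\delta_K=0$ and $\delta_{K-1}=1$. Since $N_k$ is nondecreasing, $\delta_{k-1}-\delta_k\ge\delta_k-\delta_{k+1}$ whenever $\delta_k\ge0$.
- Almost surely $c_m=O(m)$, because $N_k(u)=O(u)$ by the ergodic theorem.

Let $v$ be bounded, real and $\mathcal Y_{K-1}$-measurable. Conditioning on $\mathcal Y_{K-1}$ and using (6.2) gives
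$$\Big|\int(gv)\,\big((gv)\circ C^m\big)\,d\mathbb P\Big|\le\|v\|_\infty^2\int|a_{c_m}|\,d\mathbb P .$$
Since the $c_m$ are strictly increasing, for every $\kappa>0$ we have
$$\frac1M\sum_{m=1}^M\int|a_{c_m}|\,d\mathbb P\le\|g\|_\infty^2\,\mathbb P(c_M>\kappa M)+\frac1M\sum_{1\le h\le\kappa M}\|a_h\|_1 .$$
Let $M\to\infty$, using (6.3), and then let $\kappa\to\infty$. The left side tends to zero.

By the mean ergodic theorem, $gv$ is orthogonal to every $C$-invariant function. In particular, it is orthogonal to every bounded function $f(Z_K)$. The products $v\,f(Z_K)$ span a dense subspace of $L^2(\mathcal Y_K)$. Hence $g=0$. ∎

**Proof of Theorem 3.2.** The algebra $\mathcal I_0$ is trivial. So Lemma 6.2 exhibits $\mathcal I(\mu)$ as a tower of compact extensions, and it is distal. A weakly mixing system has no nontrivial distal factor. This proves (1).

For $1\le k<l$, Lemma 2.2 shows that $\mu_{k-1}^\flat$ is invariant under $T_{l-k}\times\mathrm{id}$. For bounded real $f$, put $\phi(\xi_k)=\mathbb E(f(\zeta_k)\mid\xi_k)$. Invariance gives
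$$\int\phi^2=\int f\,\phi=\int f\cdot(\phi\circ T_{l-k})=\int\phi\cdot(\phi\circ T_{l-k}).$$
Hence $\phi=\phi\circ T_{l-k}$, so $\phi$ is $\mathcal I(\mu_k)$-measurable. This factor is distal by (1), which proves (2).

If $\nu_k$ is weakly mixing, (A2) shows that $\zeta_k$ is independent of $\mathcal I(\mu_k)$. Then $\phi$ is constant, and $\mu_{k-1}^\flat=\mu_k\otimes\nu_k$. If this holds for all $k<l$, then $\mu=\Gamma_K(p_K\mu_K)$ for all $K<l$. This proves (3). ∎

## Appendix A. Facts from ergodic theory

All systems here are invertible and preserve a probability measure on a standard space. A system has *completely positive entropy* if every nontrivial factor has positive entropy. It is *distal* if it is obtained from the trivial system by compact extensions and inverse limits.

**(A1)** For a stationary process whose one-site marginal has finite entropy, the left tail and the right tail both coincide with the largest factor of entropy zero. In particular, a trivial tail is equivalent to completely positive entropy. This property implies weak mixing. (Rokhlin and Sinai; see [Gl, Chapter 18].)

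**(A2)** A factor of completely positive entropy is independent of every factor of entropy zero. In an ergodic system, a weakly mixing factor is independent of every distal factor. (See [Gl, Chapters 9, 10 and 18].)

**(A3)** Let $\mathcal B\subset\mathcal A$ be factors of an ergodic system with transformation $S$. If $\mathcal A$ is not a compact extension of $\mathcal B$, there is a nonzero bounded real $\mathcal A$-measurable function $g$ with
$$\frac1H\sum_{h=1}^H\big\|\mathbb E(g\cdot g\circ S^h\mid\mathcal B)\big\|_1\longrightarrow0 .$$
(Furstenberg and Zimmer; see [Fu] and [KL, Chapter 3].)
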